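\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rems}[The]{Remarks}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\kk}{\mathbf{k}}

\title{On the deviations of vector-valued chaoses in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The large deviations of a fixed Wiener chaos are created by translations, as shown by Borell and Ledoux. Augeri found the same mechanism in certain functionals of a growing number of variables of law $\nu_\alpha\propto e^{-|x|^\alpha}dx$. We determine, up to constants, what creates the deviations of a chaos in general. For chaoses of any order, with values in any normed space, generated by independent centered variables such that $\|\xi\|_{2q}\le\kappa\|\xi\|_q$, we prove two-sided estimates of moments and tails whose constants depend only on the order and on $\kappa$. This proves the conjecture of Adamczak, Lata{\l}a and Meller on Gaussian chaoses in Banach spaces. It also extends to every order the estimates of Adamczak and Lata{\l}a for variables with log-concave tails, random signs included. As applications, we obtain the speed of deviations of all vector-valued polynomials of bounded degree under $\nu_\alpha^n$, for every $\alpha>0$, and a criterion for the uniform deterministic equivalent on which Augeri's large deviations principle rests. This criterion is necessary and sufficient in the Gaussian case.
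\end{abstract}

\section{Introduction}

Borell \cite{Borell78} and Ledoux \cite{Ledoux} showed that the large deviations of a Wiener chaos come from translations. If $\Psi$ is a homogeneous chaos of order $d$ with values in a Banach space, then $t^{-d}\Psi$ satisfies a large deviations principle (LDP) with speed $t^2$ and rate function
$$x\mapsto\inf\Big\{\frac12|h|^2:\ \EE\Psi(\cdot+h)=x\Big\},$$
where $h$ runs over the Cameron--Martin space.

In many applications the chaos changes with the speed. This is the case for traces and norms of polynomials in random matrices \cite{AugeriTraces,GHR}. Augeri \cite{Augeri} carried the argument of Borell and Ledoux over to functionals $f_n$ of a vector $X_n$ of law $\nu_\alpha^n$, where $\nu_\alpha$ has density proportional to $e^{-|x|^\alpha}$ and $\alpha\in(0,2]$. In this way she explained the heavy-tail phenomena observed for Wigner matrices since the work of Bordenave and Caputo \cite{BC}. At speed $v(n)$, her main hypothesis is a \emph{uniform deterministic equivalent}: there are deterministic functions $\Phi_n$ such that for every $r>0$,
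\begin{equation}\label{U}
\sup_{\|h\|_{\ell^\alpha}\le r}\big\|f_n(X_n+v(n)^{1/\alpha}h)-\Phi_n(h)\big\|\underset{n\to\infty}{\longrightarrow}0\quad\text{in probability.}
\end{equation}
She points out that the uniformity in $h$ is a severe requirement, and verifies it model by model.

This leaves two questions. When does \eqref{U} hold, and what creates the deviations when it does not? Translations are not the only possibility: at speeds $1\ll v\ll n$, the Gaussian chaos $\sum_{i\le n}g_ig_i'$ deviates because the two sequences become correlated.

The difficulty is visible in the classical estimate of Borell \cite{Borell84} and Arcones and Gin\'e \cite{AG}. If $A$ is a $d$-linear map with values in a normed space and $G^1,\dots,G^d$ are independent standard Gaussian vectors, then up to constants depending on $d$,
\begin{equation}\label{Borell}
\|A(G^1,\dots,G^d)\|_p\asymp\sum_{J\subset\{1,\dots,d\}}p^{|J|/2}\,\EE\sup_{|h^l|\le1,\ l\in J}\big\|A\big((h^l)_{l\in J},(G^l)_{l\notin J}\big)\big\|.
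\end{equation}
As in \eqref{U}, the translations may depend on the remaining variables. The right-hand side therefore involves new suprema of chaoses, which are usually hard to estimate. The problem is to replace them by deterministic perturbations.

For real-valued Gaussian chaoses, this was achieved by Lata{\l}a \cite{Latala06}. For real-valued chaoses in symmetric variables with log-concave tails, it was done in order one by Gluskin and Kwapie\'n \cite{GK}, in order two by Lata{\l}a \cite{Latala99}, and in order three by Adamczak and Lata{\l}a \cite{AL}. The last paper treats exponential variables in every order and leaves the general case open. Kolesko and Lata{\l}a \cite{KL} dealt with log-convex tails, and Meller \cite{Meller} with order two under the condition $\|\xi\|_{2q}\le\kappa\|\xi\|_q$.

In the vector-valued case, order one is settled by the work of Dilworth and Montgomery-Smith \cite{DMS} and of Lata{\l}a and Strzelecka \cite{LS}. For Gaussian chaoses of higher order, Adamczak, Lata{\l}a and Meller \cite{ALM1,ALM2} conjectured a two-sided estimate. They proved it in a class of spaces containing the $L^q$ spaces, and up to logarithmic factors in order two. As far as we know, the problem remained open for Gaussian chaoses of order two in a general normed space, and for real chaoses of order four in random signs or in variables of law $\nu_\alpha$ with $\alpha>1$, $\alpha\ne2$.

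We solve it in every order and every normed space, for all variables satisfying $\|\xi\|_{2q}\le\kappa\|\xi\|_q$. Up to constants, the cheapest way for a chaos to deviate is always to impose deterministic means and correlations on some of its arguments, and to leave the others typical.

\section{Main results}

Let $F$ be a real vector space with a seminorm $\|\cdot\|$, and write $[d]=\{1,\dots,d\}$. We identify an array $A=(a_\ii)_{\ii\in[n]^d}$ of elements of $F$ with a $d$-linear map. Given independent random vectors $X^1,\dots,X^d$ in $\RR^n$, we consider the chaos of order $d$
$$S=A(X^1,\dots,X^d)=\sum_{\ii\in[n]^d}a_\ii X^1_{i_1}\cdots X^d_{i_d}.$$
We write $\|S\|_p=(\EE\|S\|^p)^{1/p}$, and $|\cdot|$ for the Euclidean norm of a real array.

\begin{Def}
Let $\kappa\ge2$. A real random variable $\xi$ is \emph{$\kappa$-regular} if $\EE\xi=0$, $\EE\xi^2=1$ and $\|\xi\|_{2q}\le\kappa\|\xi\|_q$ for all $q\ge1$. Its \emph{cost function} is
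$$N(t)=\begin{cases}t^2&\text{if }|t|\le1,\\ \max\big(1,-\log\PP(|\xi|\ge|t|)\big)&\text{if }|t|>1.\end{cases}$$
\end{Def}

Unless stated otherwise, the variables $X_i^l$ are independent and $\kappa$-regular, with cost functions $N_i^l$. They need not have the same law. The symbols $\lesssim$ and $\asymp$, and the letters $c,C$, refer to positive constants depending only on $d$ and $\kappa$.

Let $I\subset[d]$ be non-empty and $s\in I$. For a real array $x$ indexed by $[n]^I$, let $x_{s,i}$ be the slice obtained by fixing $i_s=i$. We set
$$B_p(I)=\bigcup_{s\in I}\Big\{x\in\RR^{[n]^I}:\ \sum_{i=1}^nN_i^s(|x_{s,i}|)\le p\Big\}.$$
When $I$ is a singleton, this is the set of translations of cost at most $p$. In general, one can think of $B_p(I)$ as a set of joint correlations of the vectors $X^l$, $l\in I$, of cost at most $p$.

A \emph{partial partition} of $[d]$ is a possibly empty family $\cP$ of disjoint non-empty subsets of $[d]$. We define
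\begin{equation}\label{defnorm}
\|A\|_{\cP,p}=\sup\Big\{\EE\Big\|\sum_\ii a_\ii\prod_{I\in\cP}x^I_{\ii_I}\prod_{l\notin\bigcup\cP}X^l_{i_l}\Big\|:\ x^I\in B_p(I)\text{ for }I\in\cP\Big\},
\end{equation}
where $\ii_I=(i_l)_{l\in I}$, and
$$m_p(A)=\max_\cP\|A\|_{\cP,p}.$$
The supremum in \eqref{defnorm} is outside the expectation, in contrast with \eqref{Borell}.

\begin{The}\label{main}
For every $p\ge2$,
$$\|S\|_p\asymp m_p(A).$$
If $F=\RR$, the maximum defining $m_p(A)$ may be restricted to the partitions of $[d]$, for which \eqref{defnorm} contains no random variable.
\end{The}

\begin{Cor}\label{tails}
For every $p\ge2$,
$$\PP\big(\|S\|>Cm_p(A)\big)\le e^{-p},\qquad\PP\big(\|S\|\ge cm_p(A)\big)\ge ce^{-p}.$$
\end{Cor}

\begin{Rems}\label{rems}
(a). For Gaussian variables, $N(t)\asymp t^2$. Let $[A]_\cP$ be the supremum in \eqref{defnorm} taken over $|x^I|\le1$. Theorem \ref{main} then reads
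$$\|S\|_p\asymp\max_\cP\ p^{|\cP|/2}[A]_\cP,$$
which is the conjecture of \cite{ALM1,ALM2}. The general upper bound of \cite{ALM2} contains further terms, such as $\EE\|\sum a_{ij}g_{ij}\|$ with independent Gaussian variables $g_{ij}$. For $S=G^1\otimes G^2$ with the trace norm, this term is of order $n^{3/2}$, whereas $\|S\|_p\asymp n+p$.

(b). Symmetric variables with log-concave tails are, after normalization, regular with a universal $\kappa$. For $F=\RR$ we thus get the estimate of \cite{AL} in every order. For random signs, $B_p(I)$ consists of the arrays such that $|x|\le\sqrt p$ and $\max_i|x_{s,i}|\le1$ for some $s\in I$.

(c). The constants do not depend on $n$ or on $F$. Corollary \ref{tails} therefore gives the speed of deviations of any sequence of chaoses of fixed order, at any level, up to constant factors in the level. It does not give a rate function. We return to this point in section \ref{introLDP}.

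(d). By Lemma \ref{compare} below, the upper bound also holds for independent centered variables whose moments are dominated by those of the $X_i^l$. In particular, the upper bound in (a) holds for sub-Gaussian variables.
\end{Rems}

\subsection{Weak and strong moments}

Theorem \ref{main} will follow from a comparison principle in which cost functions do not appear. For $J\subset[d]$, we denote by $\EE_J$ the integration with respect to $(X^l)_{l\in J}$. We write $\EE_l=\EE_{\{l\}}$ and $\|S\|_{p,J}=(\EE_J\|S\|^p)^{1/p}$. With $p'=p/(p-1)$, let
$$w_{p,J}(S)=\sup\big\{\EE\|\EE_J(\rho S)\|:\ \rho\text{ a real function of }(X^l)_{l\in J},\ \|\rho\|_{p'}\le1\big\}.$$
Thus we change the law of the vectors indexed by $J$, average over them inside the norm, and leave the other vectors untouched.

Let $F_J$ be the space of $F$-valued multilinear forms in $(X^l)_{l\notin J}$, with the seminorm $\EE\|\cdot\|$. We can view $S$ as an $F_J$-valued chaos in $(X^l)_{l\in J}$, and by duality
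\begin{equation}\label{dual}
w_{p,J}(S)=\sup\big\{\|\varphi(S)\|_p:\ \varphi\text{ in the dual unit ball of }F_J\big\}.
\end{equation}
In particular $w_{p,\emptyset}(S)=\EE\|S\|$, and $w_{p,[d]}(S)$ is the usual weak moment, which we denote by $\sigma_p(S)$.

\begin{The}\label{weakstrong}
For every $p\ge2$,
\begin{equation}\label{WS}
\|S\|_p\le C\max_{J\subset[d]}w_{p,J}(S).
\end{equation}
\end{The}

The reverse inequality holds with constant $1$ by H\"older's inequality. For $d=1$, \eqref{WS} is the theorem of \cite{LS}, where it is also shown that regularity is necessary for i.i.d.\ variables. For $d\ge2$ the intermediate sets $J$ cannot be omitted. For instance, the Gaussian chaos $S=G^1_1G^2$ in Euclidean space has $\EE\|S\|\asymp\sqrt n$ and $\sigma_p(S)\asymp p$, whereas $\|S\|_p\gtrsim\sqrt{np}$.

Let us describe the idea of the proof for $d=2$. One has to bound the radius of a random set $\cV(Y)\subset\RR^n$, which depends on $Y=X^2$. By Sudakov's minoration, $\cV(Y)$ splits into $e^p$ small cells, but these cells depend on $Y$. We take an independent copy $Y'$ of $Y$, and a third vector $H$ which is positively correlated with both. The farthest points of $\cV(Y)$ and $\cV(Y')$ are then both close to the single set $\cV(4H)$. A reverse hypercontractive inequality, applied conditionally on $H$, shows that they fall near the same cell with probability at least $ce^{-4p}$. As they are independent, the farthest point of $\cV(Y)$ has an essentially \emph{deterministic} position with probability at least $ce^{-4p}$. In $L^p$, this costs only a constant factor. This argument replaces the chaining used in \cite{Latala06,AL,ALM2}.

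\subsection{Application to polynomials under $\nu_\alpha^n$}

Let $\alpha>0$, and let $X$ have law $\nu_\alpha^n$ or $\mu_\alpha^n$, where $\mu_\alpha$ is $\nu_\alpha$ conditioned on $\RR_+$. A polynomial $f:\RR^n\to F$ of degree at most $D$ has a unique expansion
\begin{equation}\label{expansion}
f(x)=\EE f(X)+\sum_{d=1}^D\ \sum_{\substack{k_1,\dots,k_d\ge1\\k_1+\dots+k_d\le D}}\ \sum_{\ii\in[n]^d}a^\kk_\ii\prod_{l=1}^d\big(x_{i_l}^{k_l}-\EE X_1^{k_l}\big),
\end{equation}
in which $a_\ii^\kk$ vanishes when two entries of $\ii$ coincide, and is invariant under simultaneous permutations of $\ii$ and $\kk$. Let $A^\kk=(a^\kk_\ii)_\ii$. We compute $m_p(A^\kk)$ by giving the coordinates of the $l$-th vector the law of $\eps|X_1|^{k_l}$ normalized to have variance one, where $\eps$ is an independent random sign. The corresponding cost function is of order $|t|^{\alpha/k_l}$ for $|t|>1$.

\begin{The}\label{poly}
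With constants depending only on $\alpha$ and $D$, for every $p\ge2$,
$$\|f(X)-\EE f(X)\|_p\asymp\max_\kk m_p(A^\kk),$$
and the corresponding tail estimates of Corollary \ref{tails} hold.
\end{The}

This includes the range $\alpha>2$, which the method of \cite{Augeri} does not reach. If $f$ is affine in each variable, the same proof works for arbitrary regular variables. It thus describes the tails of all vector-valued functions of bounded degree on the discrete cube.

\subsection{Application to large deviations created by translations}\label{introLDP}

Let $\alpha\in(0,2]$, let $X_n$ have law $\nu_\alpha^n$, and let $v(n)\to\infty$. Let $f_n$ be polynomials of degree at most $D$ on $\RR^n$, with values in a Banach space $F$. When $\alpha<2$, we assume that $f_n$ is affine in each variable. We set
$$A_{n,k}=\EE\nabla^kf_n(X_n),\qquad\Phi_n(h)=\EE f_n\big(X_n+v(n)^{1/\alpha}h\big),$$
and we compute $m_p(A_{n,k})$ with the law $\nu_\alpha$, normalized to have variance one.

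\begin{The}\label{LDP}
(i). The uniform deterministic equivalent \eqref{U} holds as soon as
\begin{equation}\label{T}
\sup_{0<\theta\le1}\ \limsup_{n\to\infty}\ \theta^{-k/\alpha}\,m_{\theta v(n)}(A_{n,k})<\infty\qquad\text{for }1\le k\le D.
\end{equation}
(ii). Let $\alpha=2$, and assume that the $\Phi_n$ are uniformly bounded on the unit ball. Then \eqref{U} holds if and only if
\begin{equation}\label{T2}
v(n)^{|\cP|/2}[A_{n,k}]_\cP\underset{n\to\infty}{\longrightarrow}0
\end{equation}
for every $1\le k\le D$ and every partial partition $\cP$ of $[k]$ with $|\cP|<k$.
\end{The}

Combined with \cite[Theorem 2.1]{Augeri}, this gives a version of the Borell--Ledoux theorem in growing dimension. Let $\alpha=2$ and
$$I_{n,\delta}(x)=\inf\{|h|^2:\|\Phi_n(h)-x\|<\delta\},\qquad I=\sup_{\delta>0}\inf_nI_{n,\delta}.$$
Assume, as in \cite{Augeri}, that $\bigcup_n\Phi_n(\{|h|\le r\})$ is relatively compact for every $r$, and that $I=\sup_\delta\limsup_nI_{n,\delta}$. Then under \eqref{T2}, $f_n(X_n)$ satisfies an LDP with speed $v(n)$ and good rate function $I$.

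\subsection{Organization of the paper}

Section \ref{seclinear} collects estimates on linear forms in regular variables. Section \ref{secsigns} is the core of the paper and proves Theorem \ref{weakstrong} for random signs. Section \ref{secregular} extends it to regular variables. We deduce Theorem \ref{main} and Corollary \ref{tails} in section \ref{sectwosided}. The two applications are proved in sections \ref{secpoly} and \ref{secLDP}.

A chaos has finitely many coefficients, so we always assume in the proofs that $F$ is finite-dimensional. The dual unit ball of a seminorm on $F$ is then compact.

\section{Linear forms in regular variables}\label{seclinear}

Let $\beta=\log_2\kappa$. If $\xi$ is $\kappa$-regular, then for $q,\lambda\ge1$,
\begin{equation}\label{growth}
\kappa^{-1}\le\|\xi\|_1\le1,\qquad\|\xi\|_{\lambda q}\le\kappa\lambda^\beta\|\xi\|_q.
\end{equation}
With $C_0=\log(4\kappa^2)$, the Paley--Zygmund inequality applied to $|\xi|^q$ gives
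\begin{equation}\label{PZ}
\PP\big(|\xi|>\|\xi\|_q/2\big)\ge e^{-C_0q}.
\end{equation}

\begin{Lem}\label{cost}
For $q,\lambda\ge1$ and $t\in\RR$:

(a). If $N(t)\le q$, then $|t|\lesssim\|\xi\|_q\lesssim q^\beta$.

(b). $N(c\|\xi\|_q)\le q$.

(c). $N(c\lambda^{-\beta-1}t)\le N(t)/\lambda$. Consequently $B_{\lambda p}(I)\subset C\lambda^{\beta+1}B_p(I)$.
\end{Lem}

\begin{proof}
The function $N$ is even and non-decreasing on $\RR_+$. Part (a) is Markov's inequality. For (b), if $q\ge C_0$ we apply \eqref{PZ} with $q/C_0$ in place of $q$, and then \eqref{growth}. If $q<C_0$, then $c\|\xi\|_q\le1$ for $c$ small enough.

Part (c) is clear if $|t|\le1$ or $N(t)=\infty$. Otherwise let $q=N(t)\ge1$. If $q\ge\lambda$, then $|t|\lesssim\lambda^\beta\|\xi\|_{q/\lambda}$ by (a), and we apply (b). If $q<\lambda$, then $|t|\lesssim\lambda^\beta$, so that $N(c\lambda^{-\beta-1}t)\le\lambda^{-2}\le q/\lambda$.
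\end{proof}

\begin{Lem}\label{compare}
Let $(\xi_i)$ be independent and $\kappa$-regular. Let $(\eta_i)$ be independent and centered, with $\|\eta_i\|_q\le K\|\xi_i\|_q$ for all $q\ge1$. Then for $a_i\in F$ and $p\ge1$,
$$\Big\|\sum a_i\eta_i\Big\|_p\le C(\kappa,K)\Big\|\sum a_i\xi_i\Big\|_p.$$
\end{Lem}

\begin{proof}
Multiplying the variables by independent signs changes each side by a factor at most $2$, so we assume that they are symmetric. By the contraction principle \cite[Lemma 4.6]{LT}, it suffices to show that $\PP(|\eta_i|>C't)\le C'\PP(|\xi_i|>t)$ for all $t>0$, where $C'=C'(\kappa,K)$.

If $2t<\|\xi_i\|_1$, this follows from \eqref{PZ}. If $2t\ge\|\xi_i\|_\infty$, the left-hand side vanishes for $C'\ge2K$. Otherwise $2t=\|\xi_i\|_q$ for some $q\ge1$. Then $e\|\eta_i\|_{C_0q}\le C't$, and the claim follows from Markov's inequality and \eqref{PZ}.
\end{proof}

Apply this lemma to one vector $X^l$ at a time, using \eqref{dual} when $l\in J$. We see that replacing the $X_i^l$ by regular variables with comparable moments changes $\|S\|_p$ and $w_{p,J}(S)$ by bounded factors. Multiplication by independent signs also preserves the cost functions, and changes $\|A\|_{\cP,p}$ by a bounded factor. \emph{We may therefore assume that all regular variables are symmetric.}

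\subsection{Moments of linear forms}

Let $\xi=(\xi_1,\dots,\xi_n)$ have independent symmetric $\kappa$-regular coordinates, with cost functions $N_i$. For $p\ge2$ and $v\in\RR^n$, let
$$B_p=\Big\{x:\sum N_i(x_i)\le p\Big\},\qquad h_p(v)=\sup_{x\in B_p}\langle v,x\rangle,\qquad|v|_p=\|\langle v,\xi\rangle\|_p.$$
Both $h_p$ and $|\cdot|_p$ are norms, non-decreasing in each $|v_i|$. If $|v_1|\ge|v_2|\ge\cdots$, then
\begin{equation}\label{decay}
\sum_{i\le p}|v_i|\le h_p(v),\qquad|v_i|\le\frac{h_p(v)}{\sqrt{pi}}\ \text{ for }i>p,\qquad\sqrt p\,\Big(\sum_{i>p}v_i^2\Big)^{1/2}\le h_p(v).
\end{equation}
For the first two bounds, test against vectors whose first $i$ coordinates are $\pm\min(1,\sqrt{p/i})$ and whose other coordinates vanish. If the third bound failed, the vector of length $\sqrt p$ proportional to $(v_i\mathbf 1_{i>p})$ would have coordinates in $[-1,1]$ by the second. It would belong to $B_p$, which is a contradiction.

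We will twice use the thresholds
\begin{equation}\label{ell}
\ell_i=4\log(e+i/p),\qquad\text{which satisfy}\qquad\sum_{i\ge1}e^{-\ell_i/2}\le p/e.
\end{equation}
The next lemma is known, see \cite{GK,Latala97,Meller}. We include a proof in our normalization.

\begin{Lem}\label{orderone}
For $p\ge2$, $|v|_p\asymp h_p(v)$. In particular,
\begin{equation}\label{sparse}
|v|_p\lesssim\sum_i|v_i|+\max_{|I|\le p}|v\mathbf 1_I|_p.
\end{equation}
\end{Lem}

\begin{proof}
Let $x\in B_p$ and $I=\{i:|x_i|>1\}$, so that $|I|\le p$. With probability at least $(2e)^{-p}$, we have $v_i\xi_i\ge|v_ix_i|$ for all $i\in I$. Hence
\begin{equation}\label{largepart}
\sum_{i\in I}v_ix_i\le2e|v\mathbf 1_I|_p\le2e|v|_p.
\end{equation}
Let $\eps_i$ be independent signs and $\rho=\prod_{i\notin I}(1+x_i\eps_i)$. Then $\|\rho\|_1=1$ and $\|\rho\|_2\le e^{p/2}$, so $\|\rho\|_{p'}\le e$ by interpolation. Thus
$$\sum_{i\notin I}v_ix_i=\EE\rho\langle v,\eps\rangle\le e\|\langle v,\eps\rangle\|_p\le e\kappa|v|_p,$$
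by Jensen's inequality. This proves $h_p(v)\lesssim|v|_p$.

Conversely, assume $|v_1|\ge|v_2|\ge\cdots$. Let $\xi_i'=\xi_i\mathbf 1_{N_i(\xi_i)\le\ell_i}$ and $\xi''=\xi-\xi'$. We have $|\xi_i'|\lesssim\ell_i^\beta$. By \eqref{decay}, $\sum_{i\le p}|v_i\xi_i'|\lesssim h_p(v)$, and $|v_i\xi_i'|\lesssim h_p(v)/p$ for $i>p$. Bernstein's inequality and the last bound of \eqref{decay} then give $\|\langle v,\xi'\rangle\|_p\lesssim h_p(v)$.

Let $\Sigma=\sum_iN_i(\xi_i'')$. As $\PP(N_i(\xi_i)\ge s)\le e^{-s}$ for $s>1$, we get from \eqref{ell}
$$\EE e^{\Sigma/2}\le\prod_i(1+2e^{-\ell_i/2})\le e^p.$$
By Lemma \ref{cost} (c),
$$|\langle v,\xi''\rangle|\lesssim(1+\Sigma/p)^{\beta+1}h_p(v)\lesssim e^{\Sigma/(2p)}h_p(v),$$
so that $\|\langle v,\xi''\rangle\|_p\lesssim h_p(v)$. Finally, \eqref{sparse} follows from $|v|_p\lesssim h_p(v)$ and \eqref{largepart}.
\end{proof}

\subsection{A factorization of regular variables}

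Meller \cite{Meller} compares regular variables with products of variables with log-concave tails. We need the following variant, where a \emph{Rademacher series} is a sum $\sum_jb_j\eps_j$ with independent signs $\eps_j$.

\begin{Lem}\label{factor}
Let $m=\lceil4\beta\rceil$. For every $\kappa$-regular $\xi$, there is a Rademacher series $W$ of variance one such that $\|W\|_q^m\asymp\|\xi\|_q$ for all $q\ge1$.
\end{Lem}

\begin{proof}
Let $\psi(q)=\|\xi\|_q^{1/m}$, so that $\psi(2q)\le2^{1/4}\psi(q)$. Put $c_0=\psi(1)$, $c_k=\psi(2^k)-\psi(2^{k-1})$ for $k\ge1$, and
$$W=\sum_{k\ge0}c_k2^{-k}\sum_{j=1}^{2^k}\eps_{k,j}.$$
Let $q=2^a$ with $a\ge0$ an integer. The sum over $k\le a$ is bounded by $\psi(q)$, and equals $\psi(q)$ with probability at least $4^{-q}$. By the inequalities of Jensen and Khintchine,
$$\frac{\psi(q)}4\le\|W\|_q\le\psi(q)+\sum_{k>a}\psi(2^k)2^{(a-k)/2}\lesssim\psi(q).$$
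By monotonicity, $\|W\|_q\asymp\psi(q)$ for all $q\ge1$. As $\psi(2)=1$, it remains to normalize $W$.
\end{proof}

\section{Chaoses in random signs}\label{secsigns}

In this section the vectors $X^l$ are uniform on $\{-1,1\}^n$, and $|v|_p=\|\langle v,X^1\rangle\|_p$. We use three classical results. The first is Kahane's inequality \cite[Theorem 4.7]{LT}, which by iteration gives $\|S\|_2\lesssim\|S\|_1$ for chaoses of order at most $d$. The second is the case $d=1$ of \eqref{WS}, due to Dilworth and Montgomery-Smith \cite{DMS}:
\begin{equation}\label{DMS}
\Big\|\sum a_i\eps_i\Big\|_p\le C\Big(\EE\Big\|\sum a_i\eps_i\Big\|+\sigma_p\Big(\sum a_i\eps_i\Big)\Big).
\end{equation}
The third is Talagrand's Sudakov minoration for Rademacher processes.

\begin{Pro}[{\cite[Theorem 4.15]{LT}}]\label{Sudakov}
There is a universal constant $K$ with the following property. Let $\cV\subset\RR^n$ be bounded, $r=\EE\sup_{v\in\cV}|\langle v,X^1\rangle|$ and $p\ge2$. Then $\cV$ is covered by at most $e^p$ translates of $Kr(B_{\ell^1}+p^{-1/2}B_{\ell^2})$.
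\end{Pro}

By Khintchine's inequality, $\cV$ can thus be partitioned into at most $e^p$ cells of diameter at most $4Kr$ for the norm $|\cdot|_p$.

\subsection{A coupling}

Part (c) of the next lemma is a reverse hypercontractive inequality of the type introduced by Borell \cite{Borell82} and generalized by Mossel, Oleszkiewicz and Sen \cite{MOS}. We give a direct proof.

\begin{Lem}\label{coupling}
Let $Y,Y',H$ be random vectors in $\{-1,1\}^m$ such that the triples $(Y_i,Y_i',H_i)$ are independent, with
$$\PP(Y_i=y,\ Y_i'=y',\ H_i=h)=\frac18\Big(1+\frac{h(y+y')}4\Big).$$

(a). The three vectors are uniform, and $Y$ is independent of $Y'$.

(b). Given $Y$, the coordinates of $4H-Y$ are independent, centered and bounded by $5$.

(c). For every $h\in\{-1,1\}^m$ and every $B\subset\{-1,1\}^m$,
$$\PP(Y\in B,\ Y'\in B\mid H=h)\ge\PP(Y\in B\mid H=h)^4.$$
\end{Lem}

\begin{proof}
Parts (a) and (b) are immediate. Given $H=h$, the pairs $(h_iY_i,h_iY_i')$ are i.i.d. Their law $\pi$ gives mass $3/8$ to $(1,1)$, mass $1/8$ to $(-1,-1)$, and mass $1/4$ to each of the other two points. Both marginals equal $\mu=\frac58\delta_1+\frac38\delta_{-1}$. Writing $\nabla f=f(1)-f(-1)$, we have
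$$\pi(f\otimes g)=\mu(f)\mu(g)-\tfrac1{64}\nabla f\,\nabla g.$$
Let $f,g\ge0$ with $\mu(f)=\mu(g)=1$. Then $\mu(f^2)=1+\frac{15}{64}(\nabla f)^2$ and $|\nabla(f^2)|\le\frac83|\nabla f|$, and similarly for $g$. Therefore
$$\pi(f^2\otimes g^2)\ge1+\tfrac{15}{64}\big((\nabla f)^2+(\nabla g)^2\big)-\tfrac19|\nabla f\,\nabla g|\ge1.$$
By homogeneity, $\pi(f^2\otimes g^2)\ge\mu(f)^2\mu(g)^2$ for all $f,g\ge0$. Taking for $f$ and $g$ the measures of the slices of two sets $B,B'$, we get by induction on $m$ that
$$\pi^{\otimes m}(B\times B')\ge\mu^{\otimes m}(B)^2\,\mu^{\otimes m}(B')^2.$$
This implies (c).
\end{proof}

\subsection{The comparison of moments}

\begin{Pro}\label{signs}
Theorem \ref{weakstrong} holds for random signs.
\end{Pro}

\begin{proof}
We argue by induction on $d$, the case $d=1$ being \eqref{DMS}. Let $d\ge2$, and assume that \eqref{WS} holds in all smaller orders and all seminormed spaces. Let $w=\max_Jw_{p,J}(S)$, which we may assume to be positive. Let $L=\{2,\dots,d\}$, and let $T$ be the dual unit ball of $F$.

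\medskip
\textbf{Step 1: use of the induction hypothesis.}
Let $R$ be a chaos of order less than $d$. By H\"older's inequality, $w_{p,J}(R)\le\big\|\EE_l\|R\|\big\|_p$ whenever $l\notin J$. Hence
\begin{equation}\label{IH1}
\|R\|_p\lesssim\sigma_p(R)+\sum_l\big\|\EE_l\|R\|\big\|_p,
\end{equation}
where $l$ runs over the arguments of $R$. Next, viewing $S$ as a chaos of order $d-1$ with values in $L^1(X^l;F)$, we get
\begin{equation}\label{IH2}
\big\|\EE_l\|S\|\big\|_p\lesssim w\qquad\text{for every }l\in[d].
\end{equation}
Finally, viewing $S$ as a chaos of order $d-1$ with values in $L^p(X^1;F)$, we get
$$\|S\|_p\lesssim\max_{J\subset L}\ \sup_\rho\ \EE\|\EE_J(\rho S)\|_{p,\{1\}},$$
with $\rho$ as in the definition of $w_{p,J}$. If $J\ne\emptyset$, then $\EE_J(\rho S)$ is a chaos of order less than $d$. It satisfies $w_{p,J'}(\EE_J(\rho S))\le w_{p,J\cup J'}(S)$ for $J'$ disjoint from $J$, so its $L^p$ norm is at most $Cw$. For $J=\emptyset$ we apply \eqref{DMS} to $X^1$. This gives
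\begin{equation}\label{IH3}
\|S\|_p\lesssim w+\EE\sup_{t\in T}\|t(S)\|_{p,\{1\}}.
\end{equation}

For $t\in T$, define a multilinear map $V_t:(\RR^n)^L\to\RR^n$ by $\langle V_t(x),u\rangle=t(A(u,x))$. For $K\subset L$, let
$$M(K)=\EE_{L\setminus K}\ \sup_{t\in T}\ \EE_K\big|V_t(X^2,\dots,X^d)\big|_p.$$
The last term of \eqref{IH3} is $M(\emptyset)$, whereas $M(L)\le\sigma_p(S)\le w$. It is thus enough to prove that for every $K\subsetneq L$,
\begin{equation}\label{goal}
M(K)\lesssim\delta,\qquad\text{where}\quad\delta=w+\max_{K\subsetneq K'\subset L}M(K').
\end{equation}

\medskip
\textbf{Step 2: a typical event.}
Fix $K\subsetneq L$, and put $M=M(K)$, $U=L\setminus K$, $Y=(X^l)_{l\in U}$ and $Z=(X^l)_{l\in K}$. For each value $y$ of $Y$, choose $\tau(y)\in T$ maximizing $\EE|V_t(y,Z)|_p$, and set
$$\Gamma(y,z)=V_{\tau(y)}(y,z).$$
Then $\EE|\Gamma(Y,Z)|_p=M$. We apply Kahane's inequality first in $Z$, and then in $Y$, noting that $\sup_t\EE_K|V_t(Y,Z)|_p$ is a seminorm of $\bigotimes_{l\in U}X^l$. This gives $\EE|\Gamma(Y,Z)|_p^2\lesssim M^2$. By the Paley--Zygmund inequality,
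\begin{equation}\label{large}
\PP\big(|\Gamma(Y,Z)|_p\ge M/2\big)\ge2c_1,
\end{equation}
where $c_1>0$ depends only on $d$.

Complete $Y$ into a triple $(Y,Y',H)$ as in Lemma \ref{coupling}, with $m=n|U|$, independent of $(X^1,Z)$. For fixed $t$, the quantity $\|t(S)\|_{p,\{1\}\cup U}$ is a function of $Z$, which we denote by $s(t,Z)$. Consider the four variables
\begin{align*}
\Delta_1&=|V_{\tau(Y)}(4H,Z)-\Gamma(Y,Z)|_p,&\Delta_2&=\EE_1\|A(X^1,4H,Z)\|,\\
\Delta_3&=s(\tau(Y),Z),&\Delta_4&=\sum_{l\in U}\big\|\EE_l\|S\|\big\|_{p,\{1\}\cup U}.
\end{align*}
They are functions of $(Y,H,Z)$, and $\Delta_4$ depends only on $Z$. We claim that each has expectation at most $C\delta$.

As $H$ is uniform, $\EE\Delta_2=4^{|U|}\EE\|S\|$. As $Y$ and $Z$ are independent, $\EE\Delta_3\le\sigma_p(S)$. The bound on $\Delta_4$ follows from \eqref{IH2}. For $\Delta_1$, write $4H=Y+\eta$. By multilinearity,
$$\Delta_1\le\sum_{\emptyset\ne Q\subset U}\big|V_{\tau(Y)}\big((X^l)_{l\in U\setminus Q},(\eta^l)_{l\in Q},Z\big)\big|_p.$$
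Condition on $Y$. Each term is convex in each coordinate of $\eta$. By Lemma \ref{coupling} (b), its expectation can only increase when these coordinates are replaced by $5$ times independent signs. Bounding $\tau(Y)$ by a supremum over $t$, we obtain
$$\EE\Delta_1\le\sum_{\emptyset\ne Q\subset U}5^{|Q|}M(K\cup Q)\lesssim\delta.$$

By Markov's inequality and \eqref{large}, we can choose $\lambda=C\delta$ such that the event
$$\Omega=\Big\{|\Gamma(Y,Z)|_p\ge M/2,\ \max_{1\le j\le4}\Delta_j\le\lambda\Big\}$$
has probability at least $c_1$. We view $\Omega$ as a set of triples $(y,h,z)$, and we fix $z$ such that $\PP((Y,H,z)\in\Omega)\ge c_1$. In particular $\Delta_4(z)\le\lambda$.

\medskip
\textbf{Step 3: two independent copies meet.}
For a value $h$ of $H$, let $\Omega_h=\{y:(y,h,z)\in\Omega\}$. If $\Omega_h$ is not empty, then $\Delta_2(h,z)\le\lambda$. By Proposition \ref{Sudakov}, the set $\{V_t(4h,z):t\in T\}$ is then a union of at most $e^p$ cells of diameter at most $C\lambda$.

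We sort the points $y\in\Omega_h$ according to the cell containing $V_{\tau(y)}(4h,z)$, and keep the class of largest conditional probability. We obtain $B_h\subset\Omega_h$ such that
$$\PP(Y\in B_h\mid H=h)\ge e^{-p}\,\PP(Y\in\Omega_h\mid H=h).$$
Since $\Delta_1\le\lambda$ on $\Omega$, we also have
$$|\Gamma(y,z)-\Gamma(y',z)|_p\le C_1\lambda\qquad\text{for all }y,y'\in B_h,$$
with a universal constant $C_1$. If $\Omega_h$ is empty, we set $B_h=\emptyset$. By Lemma \ref{coupling} (c) and Jensen's inequality,
$$\PP(Y\in B_H,\ Y'\in B_H)\ge c_1^4e^{-4p}.$$
Let $T_z=\{t\in T:s(t,z)\le\lambda\}$. We have shown that
$$\PP\Big(\tau(Y)\in T_z,\ \ |\Gamma(Y',z)|_p\ge M/2,\ \ |\Gamma(Y,z)-\Gamma(Y',z)|_p\le C_1\lambda\Big)\ge c_1^4e^{-4p}.$$
This event does not involve $H$, and $Y$ is independent of $Y'$. We can therefore fix the value of $Y'$: there is a deterministic vector $\gamma$ with $|\gamma|_p\ge M/2$ such that
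\begin{equation}\label{deterministic}
\PP\big(\tau(Y)\in T_z,\ |\Gamma(Y,z)-\gamma|_p\le C_1\lambda\big)\ge c_1^4e^{-4p}.
\end{equation}

\medskip
\textbf{Step 4: conclusion.}
Choose a function $\rho$ of $X^1$ with $\|\rho\|_{p'}\le1$ and $\EE\rho\langle\gamma,X^1\rangle=|\gamma|_p$, and let $u=\EE(\rho X^1)$. Then $\langle\gamma,u\rangle=|\gamma|_p$, and $|\langle v,u\rangle|\le|v|_p$ for all $v$. Consider the chaos $R=A(u,Y,z)$, of order $|U|<d$, and the seminorm
$$\|a\|_z=\sup_{t\in T_z}t(a)\le\|a\|.$$
On the event in \eqref{deterministic}, $\|R\|_z\ge\langle\Gamma(Y,z),u\rangle\ge M/2-C_1\lambda$. Hence
\begin{equation}\label{almost}
M\lesssim\lambda+(\EE\|R\|_z^p)^{1/p}.
\end{equation}
The set $T_z$ is compact, convex and symmetric, so it is the dual unit ball of $\|\cdot\|_z$. Applying \eqref{IH1} with this seminorm, we get
$$(\EE\|R\|_z^p)^{1/p}\lesssim\sup_{t\in T_z}\|t(R)\|_p+\sum_{l\in U}\big\|\EE_l\|R\|\big\|_p.$$
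For $t\in T_z$ we have $|t(R)|\le|V_t(Y,z)|_p$, and thus $\|t(R)\|_p\le s(t,z)\le\lambda$. Moreover, on $\{Z=z\}$ we have $R=\EE_1(\rho S)$, so by H\"older's inequality
$$\EE_l\|R\|\le\EE_1\big(|\rho|\,\EE_l\|S\|\big)\le\big\|\EE_l\|S\|\big\|_{p,\{1\}}.$$
The sum over $l\in U$ is therefore at most $\Delta_4(z)\le\lambda$. Together with \eqref{almost}, this gives $M\lesssim\lambda$, which is \eqref{goal}.
\end{proof}

\section{From signs to regular variables}\label{secregular}

Say that a finite family of independent random vectors is \emph{$K$-good} if \eqref{WS} holds with constant $K$ for all $p\ge2$ and for all chaoses built on a subfamily, with values in any seminormed space. We denote by $YZ$ the coordinatewise product of two vectors.

\begin{Lem}\label{merge}
Assume that $(Y,Z,X^2,\dots,X^k)$ is $K$-good, and that $Y$ and $Z$ have independent symmetric $\kappa$-regular coordinates. Then $(YZ,X^2,\dots,X^k)$ is $K'$-good, where $K'$ depends only on $K$ and $\kappa$.
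\end{Lem}

\begin{proof}
Let $X^1=YZ$. Only the subfamilies containing $X^1$ need to be considered, and after relabelling we may take the whole family. Let $S=A(X^1,\dots,X^k)$ and $w=\max_{J\subset[k]}w_{p,J}(S)$.

We apply \eqref{WS} to $S$ viewed as a chaos in $(Y,Z,X^2,\dots,X^k)$. By \eqref{dual}, the terms in which $Y$ and $Z$ are both reweighted, or both untouched, are at most $w$. By symmetry, it remains to bound the term in which the reweighted vectors are $Y$ and $(X^l)_{l\in J}$, for some $J\subset\{2,\dots,k\}$.

We work in the space $F'=F_{\{1\}\cup J}$, and write $S=\sum_ia_iY_iZ_i$, where $a_i\in F'$ depends on $(X^l)_{l\in J}$. By duality, the term in question is the supremum of
$$\Big\|\sum_ib_iY_i\Big\|_p,\qquad b_i=\EE_Z\big[Z_i\,\varphi_Z(a_i)\big],$$
over measurable maps $z\mapsto\varphi_z$ into the dual unit ball of $F'$. We first fix $(X^l)_{l\in J}$, and estimate the two terms given by \eqref{sparse}. By the symmetry of the $Z_i$ and Jensen's inequality,
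\begin{equation}\label{merge1}
\sum_i|b_i|\le\EE_Z\Big\|\sum_ia_iZ_i\Big\|_{F'}\le\kappa\,\EE_1\|S\|_{F'}.
\end{equation}

Write $|v|_p=\|\langle v,X^1\rangle\|_p$. For $I\subset[n]$ with $|I|\le p$, let
$$\Lambda_I(Z)=\sup\Big\{\Big\|\sum_{i\in I}v_iZ_iY_i\Big\|_{L^p(Y)}:\ v\in\RR^I,\ |v|_p\le1\Big\}.$$
The unit ball of $(\RR^I,|\cdot|_p)$ has a $1/2$-net of cardinality at most $5^p$. The supremum is at most twice the maximum over this net, so $\|\Lambda_I\|_p\le10$. Let $v(Z)=(\varphi_Z(a_i))_i$. By the inequalities of Minkowski and H\"older, and since $p\ge2$,
\begin{equation}\label{merge2}
\Big\|\sum_{i\in I}b_iY_i\Big\|_{L^p(Y)}\le\EE_Z\big[\Lambda_I(Z)\,|v(Z)|_p\big]\le10\big(\EE_Z|v(Z)|_p^p\big)^{1/p}.
\end{equation}
The last bound does not depend on $I$. Furthermore, for every fixed $z$, \eqref{dual} gives
$$\EE_J|v(z)|_p^p=\|\varphi_z(S)\|_p^p\le w^p.$$
We insert \eqref{merge1} and \eqref{merge2} in \eqref{sparse}, and take the $L^p$ norm in $(X^l)_{l\in J}$. This gives
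$$\Big\|\sum_ib_iY_i\Big\|_p\le C(\kappa)\Big(\big\|\EE_1\|S\|_{F'}\big\|_p+w\Big).$$
The first term on the right is the $L^p$ norm of $S$ as an $F_J$-valued chaos in the subfamily $(X^l)_{l\in J}$. It is thus at most $Kw$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weakstrong}]
By \eqref{dual}, the quantity $w_{p,J}(S)$ is unchanged if we express each vector as a linear image of another one. So Proposition \ref{signs} extends to independent vectors whose coordinates are finite Rademacher series. Both sides of \eqref{WS} are seminorms dominated by $C\|\cdot\|_p$, so it extends by approximation to infinite series.

By Lemmas \ref{compare} and \ref{factor}, we may assume that $X^l=W^{l,1}\cdots W^{l,m}$, where the coordinates of the $md$ vectors $W^{l,j}$ are independent Rademacher series. These vectors form a $C$-good family. All partial products $W^{l,1}\cdots W^{l,j}$ have independent symmetric $C$-regular coordinates. We conclude by applying Lemma \ref{merge} $(m-1)d$ times.
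\end{proof}

\section{Two-sided estimates}\label{sectwosided}

Expanding the fourth power shows that $\|R\|_4\lesssim\|R\|_2$ for a real linear form $R$ in regular variables. This extends to real chaoses of order at most $d$ by Minkowski's inequality. With H\"older's inequality, we get for such chaoses
\begin{equation}\label{L1L4}
\|R\|_1\asymp\|R\|_2\asymp\|R\|_4.
\end{equation}

\subsection{The lower bound}

We follow \cite{AL,ALM2}. Let $x\in B_p(I)$, and let $s\in I$ be such that $\sum_iN_i^s(|x_{s,i}|)\le p$. Write $X^I=\bigotimes_{l\in I}X^l$. For a real array $b$ indexed by $[n]^I$, put $\zeta_i=\langle b_{s,i},X^{I\setminus\{s\}}\rangle$. By \eqref{L1L4}, $|b_{s,i}|\lesssim\EE|\zeta_i|$. Applying Lemma \ref{orderone} to $X^s$, we get
$$\langle b,x\rangle\le h_p\big((|b_{s,i}|)_i\big)\lesssim\EE h_p(\zeta)\lesssim\|\langle b,X^I\rangle\|_p.$$
By the Hahn--Banach theorem, $x=\EE(\rho_IX^I)$ for some function $\rho_I$ of $(X^l)_{l\in I}$ with $\|\rho_I\|_{p'}\lesssim1$. Taking $\rho=\prod_{I\in\cP}\rho_I$ and $J=\bigcup\cP$, we obtain
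$$\|A\|_{\cP,p}\lesssim w_{p,J}(S)\le\|S\|_p.$$

\subsection{The upper bound}

For real $A$, let $m_p^0(A)$ be the maximum of $\|A\|_{\cP,p}$ over the partitions of $[d]$. We prove by induction the two statements
$$(\mathrm R_d):\ \|S\|_p\lesssim m_p^0(A)\ \text{ for }F=\RR,\qquad\quad(\mathrm V_d):\ \|S\|_p\lesssim m_p(A)\ \text{ for every }F.$$
The statement $(\mathrm R_1)$ is Lemma \ref{orderone}.

Assume $(\mathrm R_k)$ for $k\le d$. Applying it to the real chaos $\varphi(S)$ in \eqref{dual}, we bound $w_{p,J}(S)$ by $C$ times the maximum of $\|A\|_{\cP,p}$ over the partitions $\cP$ of $J$. By Theorem \ref{weakstrong}, $(\mathrm V_d)$ follows.

It remains to deduce $(\mathrm R_d)$ from $(\mathrm V_{d-1})$ and from $(\mathrm R_k)$ for $k<d$. Let $B_p$, $h_p$, $|\cdot|_p$ and $N_i$ refer to $X^1$. Write $S=\langle\zeta,X^1\rangle$, where $\zeta$ is a chaos in $X^2,\dots,X^d$ with values in $(\RR^n,|\cdot|_p)$. Then $\|S\|_p=\|\zeta\|_p$, and we apply $(\mathrm V_{d-1})$ to $\zeta$.

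For a non-empty partial partition $\cP$ of $\{2,\dots,d\}$, the expectation in \eqref{defnorm} is at most the $L^p$ norm of the real chaos obtained by contracting $A$ with the arrays $x^I$. This chaos has order less than $d$, so its norm is at most $Cm_p^0(A)$. By Lemma \ref{orderone}, we are left with proving
\begin{equation}\label{last}
\EE h_p(\zeta)\lesssim m_p^0(A).
\end{equation}

Let $r_i=\|\zeta_i\|_2=|A_{1,i}|$. We may assume that $r_1\ge r_2\ge\cdots$. Testing against arrays whose slices are proportional to the $A_{1,i}$ shows that
$$h_p(r)\le\|A\|_{\{[d]\},p}\le m_p^0(A).$$
Given $x\in B_p$, we write $x=x'+x''$, where $x_i'=x_i\mathbf 1_{N_i(x_i)\le\ell_i}$ and $\ell_i$ is as in \eqref{ell}.

We have $|x_i'|\lesssim\ell_i^\beta$, and at most $p$ coordinates of $x$ exceed $1$ in absolute value. We separate the indices $i\le p$, those $i>p$ with $|x_i'|\le1$, and the remaining ones. H\"older's inequality gives
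$$\langle\zeta,x'\rangle\lesssim\sum_{i\le p}|\zeta_i|+\sqrt p\,\Big(\sum_{i>p}\zeta_i^2\Big)^{1/2}+p^{3/4}\Big(\sum_{i>p}\ell_i^{4\beta}\zeta_i^4\Big)^{1/4}.$$
The right-hand side does not depend on $x$. Its expectation is at most $Ch_p(r)$, by \eqref{decay}, \eqref{L1L4} and the bound $\sum_{i>p}\ell_i^{4\beta}(pi)^{-2}\lesssim p^{-3}$.

To handle $x''$, let $k_i=\lceil N_i(x_i'')\rceil$. Each $k_i$ is either $0$ or at least $\ell_i$, and $\sum_ik_i\le2p$. Let $\mathcal Y$ be the set of vectors $y$ obtained from such sequences of integers by setting $y_i=\pm\|X_i^1\|_{k_i}$ if $k_i\ne0$, and $y_i=0$ otherwise. By Lemma \ref{cost},
$$\langle\zeta,x''\rangle\lesssim\max_{y\in\mathcal Y}\langle\zeta,y\rangle\qquad\text{and}\qquad c\,\mathcal Y\subset B_p.$$
Moreover, by \eqref{ell},
$$|\mathcal Y|\le e^{2p}\prod_i\Big(1+2\sum_{k\ge\ell_i}e^{-k}\Big)\le e^{4p}.$$
Hence, using $(\mathrm R_{d-1})$,
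$$\EE\max_{y\in\mathcal Y}\langle\zeta,y\rangle\le e^4\max_{y\in\mathcal Y}\|A(y,X^2,\dots,X^d)\|_p\lesssim m_p^0(A).$$
This proves \eqref{last} and ends the proof of Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{tails}]
The first bound is Markov's inequality. By Lemma \ref{cost} (c), $m_{\lambda q}(A)\lesssim\lambda^{d(\beta+1)}m_q(A)$ for $\lambda\ge1$. In particular $\|S\|_{2q}\lesssim\|S\|_q$ for $q\ge2$. By the Paley--Zygmund inequality, $\PP(\|S\|\ge\|S\|_q/2)\ge e^{-C_2q}$ for some $C_2=C_2(d,\kappa)\ge1$. We take $q=\max(2,p/C_2)$, for which $m_p(A)\lesssim\|S\|_q$.
\end{proof}

\section{Application to polynomials under $\nu_\alpha^n$}\label{secpoly}

We will use the following consequence of Lagrange interpolation: for $b_0,\dots,b_D$ in a seminormed space,
\begin{equation}\label{Lagrange}
\max_k\|b_k\|\le C(D)\sup_{1/2\le\theta\le1}\Big\|\sum_{k=0}^D\theta^kb_k\Big\|.
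\end{equation}
From now on, constants depend on $\alpha$ and $D$.

\begin{proof}[Proof of Theorem \ref{poly}]
Let $f_d$ be the $d$-th term of the outer sum in \eqref{expansion}. Resampling each coordinate with probability $1-\theta$ and averaging is a contraction of $L^p$, which multiplies $f_d$ by $\theta^d$. By \eqref{Lagrange},
$$\|f(X)-\EE f(X)\|_p\asymp\max_d\|f_d(X)\|_p.$$
Let $X^1,\dots,X^d$ be independent copies of $X$. By the decoupling inequality for $U$-statistics with symmetric kernels \cite[Theorem 3.1.1]{dlPG},
\begin{equation}\label{decoupled}
\|f_d(X)\|_p\asymp\Big\|\sum_\kk\sum_\ii a_\ii^\kk\prod_{l=1}^d\big((X^l_{i_l})^{k_l}-\EE X_1^{k_l}\big)\Big\|_p.
\end{equation}

We now separate the exponents. Let $P_i(x)=\sum_{k=1}^Db_{ik}(x^k-\EE X_1^k)$, with coefficients in any seminormed space, and let $\eps_i$ be independent signs. We claim that
\begin{equation}\label{separate}
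\Big\|\sum_iP_i(X_i)\Big\|_p\asymp\max_k\Big\|\sum_ib_{ik}\eps_i|X_i|^k\Big\|_p.
\end{equation}
The upper bound follows from the triangle inequality and symmetrization. For the lower bound, let $\theta\in[1/2,1]$. The density of $\theta X_i$ is at most twice that of $X_i$. We can thus write $X_i=\delta_i\theta X_i'+(1-\delta_i)X_i''$, where $X_i'$ is a copy of $X_i$, $\delta_i$ is uniform on $\{0,1\}$, and all the variables $\delta_i,X_i',X_i''$ are independent. By symmetrization and two applications of Jensen's inequality,
$$2\Big\|\sum_iP_i(X_i)\Big\|_p\ge\Big\|\sum_i\eps_iP_i(X_i)\Big\|_p\ge\Big\|\sum_i\delta_i\eps_iP_i(\theta X_i')\Big\|_p\ge\frac12\Big\|\sum_i\eps_iP_i(\theta X_i')\Big\|_p.$$
The last sum is a polynomial in $\theta$, and \eqref{Lagrange} yields \eqref{separate}.

Applying \eqref{separate} successively to the $d$ vectors in \eqref{decoupled}, we find that $\|f_d(X)\|_p$ is comparable to the largest of the $L^p$ norms of the chaoses $\sum_\ii a_\ii^\kk\prod_l\eps^l_{i_l}|X^l_{i_l}|^{k_l}$. Since $\|X_1^k\|_q\asymp q^{k/\alpha}$, these variables are regular after normalization, and Theorem \ref{main} applies. The tail bounds follow as in Corollary \ref{tails}.
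\end{proof}

\section{Application to large deviations}\label{secLDP}

\begin{proof}[Proof of Theorem \ref{LDP}]
Write $v=v(n)$. Let $X_n^{(m)}$ denote the tensor power $X_n^{\otimes m}$ if $\alpha<2$, and the Wick tensor power if $\alpha=2$. In both cases,
\begin{equation}\label{Taylor}
f_n(X_n+v^{1/\alpha}h)-\Phi_n(h)=\sum_{0\le j<k\le D}\frac{v^{j/\alpha}}{j!(k-j)!}\big\langle A_{n,k},h^{\otimes j}\otimes X_n^{(k-j)}\big\rangle.
\end{equation}
Let $X^1,\dots,X^k$ be independent copies of $X_n$, and set $S_{n,k}=A_{n,k}(X^1,\dots,X^k)$. For $0\le j\le k$, let
$$R_{n,k,j}=v^{j/\alpha}\,\EE\sup_{\|h^1\|_{\ell^\alpha},\dots,\|h^j\|_{\ell^\alpha}\le1}\big\|A_{n,k}(h^1,\dots,h^j,X^{j+1},\dots,X^k)\big\|.$$
We use decoupling in the space of $j$-linear maps: \cite[Theorem 3.1.1]{dlPG} if $\alpha<2$, and its Gaussian counterpart for Wick powers \cite{AG} if $\alpha=2$. It shows that the expected supremum over $\|h\|_{\ell^\alpha}\le r$ of the norm of the term $(k,j)$ in \eqref{Taylor} is at most $Cr^jR_{n,k,j}$. When $\alpha=2$, by polarization it is also at least $cr^jR_{n,k,j}$.

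\medskip
(i). As $\alpha\le2$, the cost function satisfies $N(t)\lesssim|t|^\alpha$. By Lemma \ref{cost} (c), $cp^{1/\alpha}B_{\ell^\alpha}\subset B_p(\{l\})$. We apply the lower bound of Theorem \ref{main} conditionally on $X^{j+1},\dots,X^k$, with $p=\theta v$, and then the upper bound. For $n$ large enough, this gives
$$\theta^{j/\alpha}R_{n,k,j}\lesssim\|S_{n,k}\|_{\theta v}\lesssim m_{\theta v}(A_{n,k}).$$
Under \eqref{T}, we get $\limsup_nR_{n,k,j}=O(\theta^{(k-j)/\alpha})$ as $\theta\to0$. Hence $R_{n,k,j}\to0$ for $j<k$, and \eqref{U} follows from \eqref{Taylor}.

\medskip
(ii). Let $\alpha=2$. By Remark \ref{rems} (a),
\begin{equation}\label{gauss}
m_{\theta v}(A_{n,k})\asymp\max_\cP\ \theta^{|\cP|/2}v^{|\cP|/2}[A_{n,k}]_\cP.
\end{equation}
The only $\cP$ with $|\cP|=k$ is the partition into singletons, for which $v^{k/2}[A_{n,k}]_\cP=R_{n,k,k}$. This sequence is bounded, by the assumption on $\Phi_n$, \eqref{Lagrange} and polarization. So \eqref{T2} implies \eqref{T}, and therefore \eqref{U}.

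Conversely, assume \eqref{U}. We view \eqref{Taylor} as a Gaussian polynomial of degree at most $D$, with values in the space of bounded $F$-valued functions on the unit ball. Its moments are comparable by hypercontractivity, so by the Paley--Zygmund inequality it tends to $0$ in $L^1$. The dilation $h\mapsto\theta h$ and the Ornstein--Uhlenbeck operator with correlation $\theta$ are contractions of this $L^1$ space. They multiply the term $(k,j)$ by $\theta^j$ and by $\theta^{k-j}$ respectively. By \eqref{Lagrange}, each term tends to $0$, that is, $R_{n,k,j}\to0$ for $j<k$.

Now \eqref{Borell} gives $\limsup_n\|S_{n,k}\|_{\theta v}=O(\theta^{k/2})$. By Theorem \ref{main} and \eqref{gauss},
$$\limsup_{n\to\infty}v^{|\cP|/2}[A_{n,k}]_\cP=O\big(\theta^{(k-|\cP|)/2}\big).$$
Letting $\theta\to0$ yields \eqref{T2}.
\end{proof}

\end{document}
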